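\documentclass[a4paper,10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leg}{\mathsf{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectral determination of nearly round ellipsoids of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an ellipsoid of revolution which is close enough to a round
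sphere is determined up to isometry by its Laplace spectrum, among all smooth
closed Riemannian manifolds. The competing manifold is not assumed to be
symmetric, analytic, or close to the ellipsoid. The result holds for an open
set of mirror symmetric analytic metrics of revolution. The proof expands the
Gauss curvature in a series of diagonal values of spectral projectors on very
thin windows, which we compute from the joint spectrum of the Laplacian and of
the generator of rotations. This expansion cancels the first variation of the
determinant of the Laplacian, and the second variation then forces uniqueness.
To our knowledge, these are the first closed surfaces of nonconstant curvature
known to be determined by their spectrum.
\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification (2020)---}
58J53, 58J50, 58J52, 35P15, 37J35}

\tableofcontents

\section{Introduction}

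Let $(M,g)$ be a smooth closed Riemannian manifold and let $\Delta$ be its
Laplace--Beltrami operator. We say that $(M,g)$ is \emph{spectrally determined}
if every smooth closed Riemannian manifold whose Laplacian has the same
eigenvalues, with the same multiplicities, is isometric to $(M,g)$. Finding
such manifolds is the positive side of Kac's question \cite{Kac66}, and very
few are known.

The round two-sphere is spectrally determined. Zelditch \cite{Zel98} pointed
out that no other metric on $S^2$ was known to have this property. He proved a
uniqueness theorem within a class of surfaces of revolution, and asked for a
version in which the second metric is not assumed to have any symmetry. The
first test case is the ellipsoid of revolution. For plane domains, the
corresponding problem for ellipses of small eccentricity was solved by Hezari
and Zelditch \cite{HZ22}.

\subsection{Results}

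Let $\mathcal W$ be the Banach space of bounded holomorphic functions on the
strip $\{|\Im s|<6\}$ which are even, $\pi$-periodic and real on $\R$, with
the supremum norm. To a small $w\in\mathcal W$ we associate the metric on $S^2$
\begin{equation}\label{defgw}
g_w=ds^2+f(s)^2d\theta^2,\qquad \frac1{f(s)^2}=\frac1{\sin^2s}+w(s),
\qquad s\in[0,\pi],\ \theta\in\R/2\pi\Z .
\end{equation}
It is an analytic metric of revolution, symmetric with respect to its equator,
and $g_0$ is the round metric.

\begin{theorem}[Main result]\label{main}
There is an absolute constant $\eta>0$ with the following property. Let
$\eps\in\R$ and $w\in\mathcal W$ satisfy
\begin{equation}\label{hyp}
0<|\eps|\le\eta,\qquad \|w-\eps\|_{\mathcal W}\le\eta|\eps| .
\end{equation}
Then $(S^2,g_w)$ is spectrally determined.
\end{theorem}

After a dilation, nearly round ellipsoids of revolution satisfy \eqref{hyp}
(Lemma \ref{ellipsoid}). Since the round sphere is already known to be
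spectrally determined, we obtain the following.

\begin{corollary}\label{cor}
There is $\delta_0>0$ such that the ellipsoid
\[
\frac{x_1^2+x_2^2}{a^2}+\frac{x_3^2}{b^2}=1,
\]
with its induced metric, is spectrally determined whenever
$|b^2/a^2-1|\le\delta_0$.
\end{corollary}

Let us comment on these statements.
\begin{itemize}
\item Both oblate and oblong ellipsoids are covered, and no eccentricity in
the range is excluded. We make no assumption on the multiplicities of the
eigenvalues or on the length spectrum.
\item The set defined by \eqref{hyp} has nonempty interior in $\mathcal W$.
The theorem thus gives an infinite-dimensional family of spectrally determined
metrics. For each of them, one can hear the rotational symmetry.
\item We have not tried to compute $\eta$, or to optimize the width of the
strip. Triaxial ellipsoids and large eccentricities are not covered; see
Section \ref{further}.
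\end{itemize}

\subsection{Method of proof}

After uniformization and a dilation, write $g_w$ as $e^{2\varphi_*}g_0$, and
an isospectral metric as $e^{2\varphi}g_0$. Set $\psi=\varphi-\varphi_*$ and
$q=e^{2\varphi}-e^{2\varphi_*}$. The proof has three steps.

i. The two Laplacians have the same determinant. In a suitable gauge,
Polyakov's formula turns this into
\[
\|\psi\|_{H^1}^2\lesssim\Big|\int Kq\Big|,
\]
where $K$ is the curvature of $g_w$. The right-hand side is a priori linear in
$\psi$. We will show that it is in fact quadratic, with a small constant.

ii. Let $\Pi(x)$ be the value on the diagonal of the kernel of a smoothed
spectral projector of $g_w$. Then $\int\Pi q$ is the first variation of a
spectral invariant. Isospectrality forces it to be quadratic in $\psi$, with a
constant which grows as the window shrinks.

iii. It is therefore enough to write $K$, up to a constant, as a rapidly
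convergent series of such functions $\Pi$. This is the heart of the article
(Proposition \ref{expansion}). It depends on the surface not being round: on
the round sphere all the functions $\Pi$ are constant.

\medskip

The third step shares its setting with the work of Chabert \cite{Cha25}. On a surface of
revolution, a spectral window which is too thin for the usual wave parametrix
is a thin strip in the joint spectrum of two commuting operators. Under a twist
hypothesis, the diagonal of the projector can be read from the geometry of this
strip. In \cite{Cha25} this yields bounds for the projector. Here it yields a
completeness theorem.

We center one window on each zonal eigenvalue. The square of the $l$-th zonal
eigenfunction has top frequency $2l$ along a meridian. Other joint eigenvalues
may fall in the same window, and we cannot prevent it. However, the twist forces
them to be sparse and to have a large angular momentum, so that their
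eigenfunctions oscillate more slowly along the meridian. The functions $\Pi$
thus form an almost triangular system, which we invert in a space of analytic
functions.

Our windows have width $|\eps|/\lambda$ at frequency $\lambda$, far below those
of \cite{Cha25}, and all our bounds must be uniform as $\eps\to0$. For these
reasons we work directly on the joint spectrum rather than with oscillatory
integrals, and no estimate of \cite{Cha25} is used.

Section \ref{joint} describes the joint spectrum. Section \ref{reform} reduces
Theorem \ref{main} to Proposition \ref{expansion}, which is proved in Sections
\ref{windows} and \ref{quant}.

\subsection{Earlier works}

\subsubsection{Spectrally determined manifolds}

Round spheres of dimension at most six \cite{Tan73} and flat two-tori
\cite{BGM71} are spectrally determined, whereas there are isospectral
hyperbolic surfaces which are not isometric \cite{Vig80}. Negatively curved
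surfaces have no nontrivial isospectral deformation \cite{GK80}. For arbitrary
closed surfaces, Osgood, Phillips and Sarnak \cite{OPS88a,OPS88b} used the
determinant of the Laplacian to prove that isospectral sets are compact. Our
a priori bound on $\varphi$ follows their strategy.

Characterizing a shape as the extremizer of a combination of spectral
invariants is a classical device. Watanabe \cite{Wat00} applied it to heat
invariants, and obtained spectrally determined ovals close to the disk. To
reach a \emph{prescribed} surface, we need a combination of infinitely many
invariants. The argument of \cite{HZ22} for ellipses is different, and goes
through the wave trace and the rigidity of integrable billiards.

\subsubsection{Earlier results for surfaces of revolution}

Br\"uning and Heintze \cite{BH84} proved that a mirror symmetric surface of
revolution is determined by its spectrum among surfaces of the same kind. Their
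proof extracts the zonal eigenvalues from the spectrum. Zelditch \cite{Zel98}
removed the mirror symmetry, for analytic surfaces with one equator, a twist
condition and a simple length spectrum. In both results, \emph{both} surfaces
are assumed to be surfaces of revolution. These are the closest earlier
statements to Theorem \ref{main}.

The completeness of the squared eigenfunctions of a symmetric Sturm--Liouville
problem goes back to Borg \cite{Bor46}. Proposition \ref{expansion} is a
version of this fact in which the zonal eigenvalues need not be separated from
the rest of the spectrum.

\subsubsection{Spectral projectors on thin frequency intervals}

Colin de Verdi\`ere \cite{CdV80} wrote the Laplacian of a surface of revolution
with one equator as a function of two commuting operators with periodic flows.
Bleher \cite{Ble94} studied the resulting lattice point problem under a twist
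hypothesis. Chabert \cite{Cha25} used this structure to bound the
$L^2\to L^\infty$ norm of the projector on $[\lambda-\delta,\lambda+\delta]$,
away from the poles, for $\delta\ge\lambda^{-1/32}$. Her class of surfaces
contains the ellipsoids of Corollary \ref{cor} other than the sphere. See
\cite{Cha26} for $L^4$ norms.

\section{The joint spectrum of a nearly round surface of revolution}\label{joint}

\subsection{Notations, definitions, first results}

Throughout, $w$ satisfies \eqref{hyp} and $\eta$ is small. The constants in
$O(\cdot)$ and $\lesssim$ are absolute, unless a subscript says otherwise. We
denote by $\Delta_0$ the round Laplacian, by $d\mu$ the round probability
measure on $S^2$, and by $P_m$ the Legendre polynomials. The operator $\Delta$
and the curvature $K$ are those of $g_w$. Set
\[
F=\frac{f}{\sin s}=(1+w\sin^2s)^{-1/2},\qquad
W=\frac{\Delta_0\sqrt F}{\sqrt F},
\]
where $\Delta_0=\partial_s^2+\cot s\,\partial_s$ on functions of $s$. Since
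$K=-f''/f$, we have $F(K-1)=-F''-2F'\cot s$.

These functions are even, $\pi$-periodic and holomorphic in the strip, because
the derivative of an even $\pi$-periodic function vanishes on $\pi\Z$. By
\eqref{hyp} and Cauchy's estimates, we have on $\{|\Im s|\le5\}$
\begin{equation}\label{firstorder}
\begin{gathered}
F=1-\tfrac\eps2\sin^2s+O(\eta|\eps|),\qquad
W=-\eps P_2(\cos s)+O(\eta|\eps|),\\
F(K-1)=\eps(4\cos^2s-1)+O(\eta|\eps|).
\end{gathered}
\end{equation}

\subsection{The model of ellipsoids of revolution}

\begin{lemma}\label{ellipsoid}
If $b^2/a^2=1+\delta$ with $|\delta|$ small, then the ellipsoid of Corollary
\ref{cor} is homothetic to $(S^2,g_w)$, where
$\|w-\delta/2\|_{\mathcal W}\lesssim\delta^2$.
\end{lemma}

\begin{proof}
For $a=1$ the metric is $(1+\delta\sin^2t)\,dt^2+\sin^2t\,d\theta^2$. Let
$\pi c$ be the distance between the poles, so that $c=1+\delta/4+O(\delta^2)$.
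After dividing the metric by $c^2$, it has the form \eqref{defgw}, with
\[
s=c^{-1}\int_0^t(1+\delta\sin^2t')^{1/2}dt',\qquad f=c^{-1}\sin t .
\]
The function $s-t$ is odd and $\pi$-periodic. On any fixed strip it is
holomorphic for small $\delta$, and equals
$-\frac\delta8\sin2t+O(\delta^2)$. Inverting, we get
$t=s+\frac\delta8\sin2s+O(\delta^2)$, and therefore
\[
F=1-\tfrac\delta4\sin^2s+O(\delta^2)\qquad\text{on }\{|\Im s|\le7\}.
\]
The function $F$ is even and $\pi$-periodic, and $F(0)=1$. Hence
$w=(F^{-2}-1)/\sin^2s$ is holomorphic, and the maximum principle gives
$w=\delta/2+O(\delta^2)$.
\end{proof}

\subsection{The two commuting operators}

The Laplacian commutes with $\frac1i\partial_\theta$. Multiplication by
$\sqrt F$ is unitary from $L^2(S^2,g_w)$ to $L^2(S^2,g_0)$, and
\[
\sqrt F\,(-\Delta)\,\frac1{\sqrt F}=-\Delta_0+W-w\,\partial_\theta^2 .
\]
On functions $v(s)e^{ik\theta}$, $k\in\Z$, this operator acts as
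\begin{equation}\label{Hk}
H_k=L_k+V_k,\qquad
L_k=-\partial_s^2-\cot s\,\partial_s+\frac{k^2}{\sin^2s},\qquad
V_k=W+k^2w,
\end{equation}
on $L^2((0,\pi),\frac12\sin s\,ds)$. The normalized associated Legendre
functions $\Leg_m^k(s)$, $m\ge|k|$, form a real orthonormal basis of this
space, and $L_k\Leg_m^k=m(m+1)\Leg_m^k$. They are trigonometric polynomials,
and $\Leg_m^0=\sqrt{2m+1}\,P_m(\cos s)$.

For $0\le t\le1$, an eigenfunction of $L_k+tV_k$ comes from a smooth function
on $S^2$. It is thus $\sin^{|k|}s$ times a smooth function of $\cos s$. The
eigenvalues are simple: for two eigenfunctions with the same eigenvalue,
$\sin s\,(v_1v_2'-v_1'v_2)$ is constant and vanishes at the poles.

Let $E_{l,k}$, $l\ge|k|$, be the eigenvalues of $H_k$ in increasing order, and
let $v_{l,k}$ be real normalized eigenfunctions. The $E_{l,k}$ form the
spectrum of $-\Delta$, with the orthonormal eigenbasis
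\begin{equation}\label{basis}
(4\pi F)^{-1/2}\,v_{l,k}(s)\,e^{ik\theta}.
\end{equation}
By simplicity and the symmetries of $V_k$, we have $v_{l,k}(\pi-s)=\pm
v_{l,k}(s)$, and $v_{l,k}^2$ is even and $\pi$-periodic. By the min-max
principle,
\begin{equation}\label{rough}
E_{l,k}=l(l+1)+O\big(|\eps|(1+k^2)\big),
\end{equation}
and the same bound holds for the eigenvalues of $L_k+tV_k$.

\subsection{The twist}

Denote by $\bar V=\frac1\pi\int_0^\pi V\,ds$ the average of a function along a
meridian. The next lemma gives the first terms of the normal form of
\cite{CdV80} near the meridians, uniformly in $\eps$. Up to normalization,
$\bar w=\eps(1+O(\eta))$ is the derivative of the rotation number there, that
is, the twist of \cite{Ble94,Cha25}.

\begin{lemma}\label{twist}
For $l\ge1$ and $|k|\le l$, we have
\begin{align}
E_{l,k}&=l(l+1)+\bar W+\bar w\,k^2
 +O\Big(|\eps|\,\frac{(1+k^2)^2}{l^2}\Big),\label{law}\\
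E_{l,k}-E_{l,0}&=\eps k^2\Big(1+\frac3{(2l-1)(2l+3)}\Big)
 +O_l(\eta|\eps|).\label{low}
\end{align}
\end{lemma}

\begin{proof}
Formula \eqref{low} is first order perturbation theory. Indeed
$V_k=\eps(k^2-P_2(\cos s))+O_l(\eta|\eps|)$, and
\[
\big\langle P_2(\cos s)\Leg_l^k,\Leg_l^k\big\rangle
=\frac{l(l+1)-3k^2}{(2l-1)(2l+3)} .
\]

For \eqref{law} we use a virial identity. Let $E=E(t)$ be the $l$-th eigenvalue
of $L_k+tV_k$, with normalized eigenfunction $v$. Set
$\rho=\frac12v^2\sin s$, so that $\int_0^\pi\rho=1$ and
$E'(t)=\int_0^\pi V_k\rho$. The function $Y=v\sqrt{\sin s}$ solves
\[
Y''=(U-E)Y,\qquad U=\frac{k^2-1/4}{\sin^2s}-\frac14+tV_k .
\]
Hence $\rho'''=4(U-E)\rho'+2U'\rho$. Let $h(s)=\int_0^s(V_k-\bar V_k)$. This
function is odd and $\pi$-periodic, and
$\|h\|_{C^3}\lesssim\Gamma:=|\eps|(1+k^2)$. We have
\begin{equation}\label{virial}
\frac d{ds}\Big[h\rho''-h'\rho'+h''\rho-4(U-E)h\rho\Big]
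=\big(h'''-2U'h-4(U-E)h'\big)\rho .
\end{equation}

The bracket tends to $0$ as $s\to0$. For $k\ne0$ this follows from
$\rho=O(s^3)$ and the corresponding bounds on its derivatives. For $k=0$ we have
$\rho=cs+O(s^3)$, and the second and fourth terms tend to $-ch'(0)$ and
$ch'(0)$, while the others tend to $0$. The same holds as $s\to\pi$.

The singular part of $2U'h+4Uh'$ is
$(4k^2-1)(h'\sin s-h\cos s)/\sin^3s$. The function $h'\sin s-h\cos s$ vanishes
at $0$ and $\pi$, and its derivative is $(h''+h)\sin s=O(\Gamma\sin^2s)$. It is
therefore $O(\Gamma\sin^3s)$. Integrating \eqref{virial}, we find
\[
4E\Big|\int_0^\pi(V_k-\bar V_k)\rho\Big|
=\Big|\int_0^\pi(2U'h+4Uh'-h''')\rho\Big|\lesssim\Gamma(1+k^2).
\]
Since $E\gtrsim l^2$ by \eqref{rough}, this gives
$E'(t)=\bar V_k+O(\Gamma(1+k^2)/l^2)$. It remains to integrate over
$t\in[0,1]$.
\end{proof}

\section{Reformulation of the problem as an expansion in thin spectral
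projectors}\label{reform}

\subsection{The smoothed projectors}

\begin{definition}
Let $\chi(t)=\max(1-4|t|,0)$. For $l\ge0$, let $\Pi_l$ be the restriction to
the diagonal of the kernel of a smoothed spectral projector:
\[
\Pi_l(x)=\chi\Big(\frac{-\Delta-E_{l,0}}{|\eps|}\Big)(x,x).
\]
The \emph{$l$-th window} is the interval $\{|E-E_{l,0}|\le|\eps|/4\}$.
\end{definition}

The following proposition is proved in Sections \ref{windows} and \ref{quant}.

\begin{proposition}\label{expansion}
If $\eta$ is small enough, then $E_{1,0}$ is a simple eigenvalue of $-\Delta$,
and it is the only eigenvalue in its window. Moreover, there are real numbers
$c_l$ such that
\[
K=c_0+\sum_{l\ge1}c_l\,\Pi_l\quad\text{uniformly on }S^2,\qquad
|c_1|\lesssim|\eps|,\qquad\sum_{l\ge2}e^{4l}|c_l|\lesssim\eta|\eps| .
\]
\end{proposition}

In the rest of this section we deduce Theorem \ref{main}. Integrals are taken
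with respect to $d\mu$, and gradients with respect to $g_0$.

\subsection{Reduction to a well-chosen conformal gauge}

We use three known results.

i. \emph{Polyakov's formula} \cite{OPS88a}. If $\varphi$ is smooth and
$\int e^{2\varphi}=1$, then
\[
\log\det(-\Delta_{e^{2\varphi}g_0})-\log\det(-\Delta_0)=-\tfrac13S(\varphi),
\qquad S(\varphi):=\int|\nabla\varphi|^2+2\int\varphi .
\]
The determinant is defined by zeta regularization of the nonzero eigenvalues,
so $S(\varphi)$ is a spectral invariant.

ii. \emph{Hersch's lemma} \cite{Her70}. Every smooth metric conformal to $g_0$
has a pullback $e^{2\varphi}g_0$ by a M\"obius transformation such that
$\int x_ie^{2\varphi}=0$ for $i=1,2,3$.

iii. \emph{Onofri's inequality and its improvement.} For every
$\varphi\in H^1(S^2)$,
\begin{equation}\label{onofri}
\log\int e^{2\varphi}\le\alpha\int|\nabla\varphi|^2+2\int\varphi
\end{equation}
holds with $\alpha=1$ \cite{Ono82}. If $\int x_ie^{2\varphi}=0$ for $i=1,2,3$,
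it holds with $\alpha=1/2$ \cite{GM18}. Any $\alpha<1$, as in \cite{CY87},
would be enough for us.

\medskip

Let $(M,g)$ be isospectral to $(S^2,g_w)$. The multiplicity of the eigenvalue
$0$ shows that $M$ is connected, and Weyl's law shows that it is a surface. The
expansion of the heat trace \cite{MS67} gives its area and its Euler
characteristic. Hence $M$ is a sphere with the same area as $g_w$. Set
$\kappa=4\pi/\Area(g_w)=1+O(\eps)$.

\begin{lemma}\label{gauge}
The metrics $\kappa g_w$ and $\kappa g$ are isometric to
$\varrho_*g_0=e^{2\varphi_*}g_0$ and $\varrho g_0=e^{2\varphi}g_0$, where:

i. $\varphi_*$ is invariant under the rotations about the $x_3$ axis and under
$x_3\mapsto-x_3$.

ii. $\int\varrho=\int\varrho_*=1$ and $\int x_i\varrho=\int x_i\varrho_*=0$ for
$i=1,2,3$.

iii. $\|\varphi_*\|_{L^\infty}+\|\varphi_*\|_{H^1}+\|\varphi\|_{H^1}
\lesssim|\eps|$.

iv. The eigenfunction of $\varrho g_0$ with eigenvalue $E_{1,0}/\kappa$ is
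orthogonal to $x_1$ and $x_2$ in $L^2(d\mu)$.
\end{lemma}

\begin{proof}
Define a new colatitude $r$ by
\[
\tan\frac r2=e^{b(s)}\tan\frac s2,\qquad
b(s)=\int_{\pi/2}^s\Big(\frac1{f(\sigma)}-\frac1{\sin\sigma}\Big)d\sigma .
\]
The function $b$ is smooth on the sphere, $b=O(\eps)$, and $dr/\sin r=ds/f$.
Thus $(s,\theta)\mapsto(r,\theta)$ is a diffeomorphism of $S^2$ which commutes
with the symmetries, and
\[
\kappa g_w=e^{2\varphi_*}(dr^2+\sin^2r\,d\theta^2),\qquad
e^{\varphi_*}=\sqrt\kappa\,\frac{f(s)}{\sin r}=1+O(\eps).
\]
This gives i, and ii for $\varrho_*$. The curvature $K_*=K/\kappa$ of
$\varrho_*g_0$ satisfies
\begin{equation}\label{gauss}
1-\Delta_0\varphi_*=K_*\varrho_*=1+O(\eps).
\end{equation}
Hence $\|\varphi_*\|_{H^1}\lesssim|\eps|$. As $\int\varphi_*\le0$ by Jensen's
inequality, we get $S(\varphi_*)\lesssim\eps^2$.

Uniformization and Hersch's lemma give $\varphi$ satisfying ii. By
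\eqref{onofri} with $\alpha=1/2$, Jensen's inequality and Polyakov's formula,
\[
-\tfrac14\int|\nabla\varphi|^2\le\int\varphi\le0,\qquad
\tfrac12\int|\nabla\varphi|^2\le S(\varphi)=S(\varphi_*)\lesssim\eps^2 .
\]
This proves iii. Finally, the component of degree one of the eigenfunction in
iv is a linear function. We pull back $\varrho g_0$ by a rotation so that it
becomes a multiple of $x_3$. This preserves ii and iii.
\end{proof}

From now on we set
\[
\psi=\varphi-\varphi_*,\qquad
q=\varrho-\varrho_*=\varrho_*(e^{2\psi}-1),\qquad
N=\|\psi\|_{H^1}\lesssim|\eps| .
\]
The functions $K$ and $\Pi_l$ are transported by the isometry of Lemma
\ref{gauge}.

\begin{lemma}\label{coercive}
We have $\|q\|_{L^2}\lesssim N$ and $N^2\lesssim|\int Kq|$.
\end{lemma}

\begin{proof}
By \eqref{onofri}, $e^{2|\psi|}$ is bounded in $L^4$. H\"older's and Sobolev's
inequalities then give
\[
\|e^{2\psi}-1\|_{L^2}\lesssim N,\qquad
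\|e^{2\psi}-1-2\psi-2\psi^2\|_{L^1}\lesssim N^3 .
\]
The first claim follows. Moreover $\|q-2\psi\|_{L^1}\lesssim|\eps|N$. Since
$\int q=\int x_iq=0$, the components of $\psi$ of degrees $0$ and $1$ are
$O(|\eps|N)$. For degrees $l\ge2$ we have
$l(l+1)-2\ge\frac47(l(l+1)+1)$. Therefore
\begin{equation}\label{positive}
\int|\nabla\psi|^2-2\int\psi^2\ge\tfrac12N^2 .
\end{equation}

On the other hand, by \eqref{gauss},
\begin{gather*}
0=S(\varphi)-S(\varphi_*)=\int|\nabla\psi|^2+2\int K_*\varrho_*\psi,\\
\int K_*q=2\int K_*\varrho_*\psi+2\int\psi^2+O(|\eps|N^2).
\end{gather*}
So the left-hand side of \eqref{positive} equals $-\int K_*q+O(|\eps|N^2)$.
The error is absorbed for small $\eta$.
\end{proof}

\subsection{Quadratic estimates for the projectors}

Let $\mathcal H=H^1(S^2;\R)/\R$, with the scalar product
$\langle u,v\rangle=\int\nabla u\cdot\nabla v$. For a smooth positive
probability density $\sigma$, define the operator $A_\sigma$ on $\mathcal H$ by
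\[
\langle A_\sigma u,v\rangle=\int\sigma uv-\int\sigma u\int\sigma v .
\]
The Dirichlet form is conformally invariant. Hence $A_\sigma$ has an orthonormal
basis of eigenvectors, which are the nonconstant eigenfunctions of
$\sigma g_0$, and its eigenvalues are the inverses of their Laplace eigenvalues.

In particular $A_{\varrho_*}$ and $A_\varrho$ have the same eigenvalues
$\mu_i\to0$. Let $(e_i)$ and $(\tilde e_i)$ be corresponding orthonormal bases.
We represent $e_i$ by the function with $\int\varrho_*e_i=0$. If
$B=A_\varrho-A_{\varrho_*}$, then
\begin{equation}\label{diag}
\int qe_i^2=\langle Be_i,e_i\rangle+\Big(\int qe_i\Big)^2,\qquad
\sum_i\Big(\int qe_i\Big)^2\lesssim N^2 .
\end{equation}
The last bound is Bessel's inequality for the linear form $u\mapsto\int qu$ on
$\mathcal H$.

\begin{lemma}\label{hs}
We have $\|B\|_{\HS}\lesssim N$ and $\|A_{\varrho_*}-A_1\|_{\HS}\lesssim|\eps|$.
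\end{lemma}

\begin{proof}
Let $Y_i$ be an $L^2(d\mu)$-orthonormal basis of real nonconstant spherical
harmonics, with eigenvalues $\Lambda_i$. The $Y_i/\sqrt{\Lambda_i}$ form an
orthonormal basis of $\mathcal H$. Using
$2\Lambda_i^{-1}\Lambda_j^{-1}\le\Lambda_i^{-2}+\Lambda_j^{-2}$ and the
addition theorem, we get
\[
\sum_{i,j}\frac{(\int qY_iY_j)^2}{\Lambda_i\Lambda_j}
\le\sum_i\frac{\|qY_i\|_{L^2}^2}{\Lambda_i^2}
=\|q\|_{L^2}^2\sum_{l\ge1}\frac{2l+1}{l^2(l+1)^2}\lesssim N^2 .
\]
The rest of the form of $B$ is $-\int qu\int\varrho v-\int\varrho_*u\int qv$.
It has rank at most two and norm $O(\|q\|_{L^2})$. The second bound is proved
in the same way, with $\varrho_*-1$ in place of $q$.
\end{proof}

The next lemma is an elementary case of Koplienko's second order trace
estimate \cite{Kop84}. We prove it with the doubly stochastic matrix of Hoffman
and Wielandt \cite{HW53}. It requires no gap between the eigenvalues.

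\begin{lemma}\label{trace}
If $\zeta$ is Lipschitz and compactly supported in $(0,\infty)$, then
\[
\Big|\sum_i\zeta(\mu_i)\langle Be_i,e_i\rangle\Big|
\le\tfrac12\operatorname{Lip}(\zeta)\,\|B\|_{\HS}^2 .
\]
\end{lemma}

\begin{proof}
Let $p_{ij}=\langle e_i,\tilde e_j\rangle^2$. The rows and columns of this
matrix sum to $1$. From
$\langle Be_i,\tilde e_j\rangle=(\mu_j-\mu_i)\langle e_i,\tilde e_j\rangle$, we
deduce
\[
\langle Be_i,e_i\rangle=\sum_jp_{ij}(\mu_j-\mu_i),\qquad
\|B\|_{\HS}^2=\sum_{i,j}p_{ij}(\mu_j-\mu_i)^2 .
\]
Let $Z(x)=\int_0^x\zeta$. Only finitely many $Z(\mu_i)$ are nonzero, so
$\sum_{i,j}p_{ij}(Z(\mu_j)-Z(\mu_i))=0$. It remains to multiply
\[
|Z(\mu_j)-Z(\mu_i)-\zeta(\mu_i)(\mu_j-\mu_i)|
\le\tfrac12\operatorname{Lip}(\zeta)(\mu_j-\mu_i)^2
\]
by $p_{ij}$ and to sum.
\end{proof}

\begin{lemma}\label{quadratic}
We have $|\int\Pi_1q|\lesssim N^2$, and
$|\int\Pi_lq|\lesssim l^6|\eps|^{-1}N^2$ for $l\ge2$.
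\end{lemma}

\begin{proof}
Since $\int\varrho_*e_i^2=\mu_i$, we have for $l\ge1$
\[
\Pi_l=\frac1{\Area(g_w)}\sum_i\zeta_l(\mu_i)\,e_i^2,\qquad
\zeta_l(x)=\frac1x\,\chi\Big(\frac{\kappa/x-E_{l,0}}{|\eps|}\Big).
\]
On the support of $\zeta_l$, $1/x$ is comparable to $l^2$. Hence
$\|\zeta_l\|_\infty\lesssim l^2$ and
$\operatorname{Lip}(\zeta_l)\lesssim l^6/|\eps|$. The bound for $l\ge2$ follows
from \eqref{diag} and Lemmas \ref{hs} and \ref{trace}.

For $l=1$ we must avoid the factor $|\eps|^{-1}$, and we use the choice of
rotation. Let $e$ and $\tilde e$ be the normalized eigenvectors of
$A_{\varrho_*}$ and $A_\varrho$ for the simple eigenvalue
$\nu=\kappa/E_{1,0}$. Then $\Pi_1$ is a bounded multiple of $e^2$. By
\eqref{diag}, it suffices to prove that $|\langle Be,e\rangle|\lesssim N^2$.

Let $e',e''$ be the eigenvectors of $A_{\varrho_*}$ associated with
$E_{1,\pm1}$. The eigenvalues of $e,e',e''$ are $\frac12+O(\eps)$, and all the
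others are at most $\frac16+O(\eps)$. The operator $A_1$ equals $\frac12$ on
linear functions and is at most $\frac16$ on their orthogonal complement. By
Lemma \ref{hs}, $e'$ and $e''$ are thus at distance $O(\eps)$ from the linear
functions. They are orthogonal to $x_3$, because they depend on the angle
through $e^{\pm i\theta}$. So they are at distance $O(\eps)$ from the span of
$x_1,x_2$.

Write $\tilde e=ae+\xi$ with $\xi\perp e$. Both $e$ and $\tilde e$ are
orthogonal to $x_1,x_2$ in $\mathcal H$, by Lemma \ref{gauge} i and iv, and so
is $\xi$. Therefore
\[
|\langle\xi,e'\rangle|+|\langle\xi,e''\rangle|\lesssim|\eps|\,\|\xi\| .
\]
Since $(A_{\varrho_*}-\nu)\tilde e=-B\tilde e$, the component of $\xi$
orthogonal to $e',e''$ has norm $O(\|B\|)$. It follows that
$\|\xi\|\lesssim\|B\|\lesssim N$, and that $|a|\ge1/2$. The same equation gives
$\langle B\tilde e,e\rangle=0$. Hence
\[
|\langle Be,e\rangle|=|a|^{-1}|\langle B\xi,e\rangle|\lesssim N^2 .\qedhere
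\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}

Recall that $\int q=0$. Lemma \ref{coercive}, Proposition \ref{expansion} and
Lemma \ref{quadratic} give
\[
N^2\lesssim\Big|\int Kq\Big|
\le\sum_{l\ge1}|c_l|\,\Big|\int\Pi_lq\Big|
\lesssim\Big(|\eps|+\frac1{|\eps|}\sum_{l\ge2}l^6|c_l|\Big)N^2
\lesssim\eta N^2 .
\]
The constants are absolute, so $N=0$ if $\eta$ is small enough. Then
$\varphi=\varphi_*$, and $g$ is isometric to $g_w$. \qed

\section{The thin projectors: analysis of the windows}\label{windows}

We turn to Proposition \ref{expansion}. Let $\mathcal N_l$ be the set of pairs
$(l',k)\ne(l,0)$ such that $E_{l',k}$ lies in the $l$-th window. By
\eqref{basis},
\begin{equation}\label{Rl}
R_l:=4\pi F\,\Pi_l=v_{l,0}^2+\sum_{(l',k)\in\mathcal N_l}
\chi\Big(\frac{E_{l',k}-E_{l,0}}{|\eps|}\Big)v_{l',k}^2 .
\end{equation}
By \eqref{rough}, $\mathcal N_0$ is empty, and every $(l',k)\in\mathcal N_l$
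satisfies
\begin{equation}\label{crude}
k\ne0,\qquad l/2\le l'\le2l,\qquad|k|\le2l .
\end{equation}
For $l\gtrsim1/|\eps|$, the groups of eigenvalues with different values of $l$
overlap, and $\mathcal N_l$ need not be empty. The twist shows that it is small
in the following weighted sense.

\begin{lemma}\label{count}
Let $\gamma>0$. If $\eta$ is small enough depending on $\gamma$, then
$\mathcal N_1$ is empty and
\[
\sum_{(l',k)\in\mathcal N_l}\exp\Big(-\frac{k^2}{4(l+1)}\Big)\le\gamma
\qquad\text{for all }l\ge0 .
\]
\end{lemma}

\begin{proof}
We first choose a large $l_0$ depending on $\gamma$, and then $\eta$.

i. \emph{The case $1\le l\le l_0$.} For small $\eta$, \eqref{rough} forces
$l'=l$. Then \eqref{low} gives $|E_{l,k}-E_{l,0}|\ge|\eps|/2$ for $k\ne0$. So
$\mathcal N_l$ is empty.

ii. \emph{The case $l>l_0$ and $|k|>l^{3/5}$.} By \eqref{crude}, these pairs
contribute $O(l^2\exp(-l^{1/5}/8))$. This is at most $\gamma/2$ if $l_0$ is
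large.

iii. \emph{The case $l>l_0$ and $1\le|k|\le l^{3/5}$.} The errors in
\eqref{law}, for $(l',k)$ and for $(l,0)$, are $O(|\eps||k|l^{-1/5})$. Since
$|\bar w-\eps|\le\eta|\eps|$, we obtain for $l_0$ large
\begin{equation}\label{strip}
\big|l'(l'+1)-l(l+1)+\bar wk^2\big|
\le\tfrac14|\eps|+C|\eps||k|l^{-1/5}\le\tfrac12|\bar w||k| .
\end{equation}
This excludes $l'=l$. For a given $l'$, it has at most one solution $k>0$,
since two solutions $k<k'$ would satisfy $k'^2-k^2\le(k+k')/2$. Finally,
\eqref{strip} implies $l|l-l'|\le2|\eps|k^2$, hence
\[
\frac{k^2}{l+1}\ge\frac{|l-l'|}{4|\eps|} .
\]
These pairs thus contribute at most $4\sum_{j\ge1}e^{-j/(16|\eps|)}$, which is
at most $\gamma/2$ for small $\eta$.
\end{proof}

\section{The thin projectors: quantitative estimates in the complex
domain}\label{quant}

\subsection{Growth of the joint eigenfunctions}

We measure the top frequency of an eigenfunction by its growth for complex $s$.
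Lemma \ref{legendre} in the appendix states that
\begin{equation}\label{leg}
|\Leg_m^k(s)|\lesssim\exp\Big(my-\frac{k^2}{3m}\Big),\qquad y=|\Im s|\in[1,3],
\end{equation}
where $k^2/m$ is read as $0$ when $m=0$. It is essential that no power of $m$
is lost here, since $l$ is unbounded for fixed $\eps$.

\begin{lemma}\label{growth}
The functions below extend holomorphically to $\{|\Im s|<3\}$, and continuously
to its closure. For $y=|\Im s|\in[1,3]$ and a suitable choice of the sign of
$v_{l,0}$, we have
\begin{align}
|v_{l,0}(s)-\Leg_l^0(s)|&\lesssim|\eps|\,e^{ly},\label{zonal}\\
|v_{l',k}(s)|&\lesssim\exp\Big(ly-\frac{k^2}{8(l+1)}\Big)
\qquad\text{for }(l',k)\in\mathcal N_l .\label{partner}
\end{align}
\end{lemma}

\begin{proof}
We use exponential weights in the degree, in the manner of Combes and Thomas
\cite{CT73}. By \eqref{firstorder}, $V_k=\sum_nV_{k,n}\cos ns$ with
$|V_{k,n}|\lesssim|\eps|(1+k^2)e^{-5n}$. Multiplication by $\cos s$ is
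tridiagonal in the basis $(\Leg_m^k)_m$, and $\cos ns$ is a polynomial of
degree $n$ in $\cos s$, bounded by $1$. Therefore
\[
|\langle V_k\Leg_m^k,\Leg_{m'}^k\rangle|
\lesssim|\eps|(1+k^2)\,e^{-5|m-m'|} .
\]
Let $v=\sum_ma_m\Leg_m^k$ be a normalized eigenfunction of $H_k$ with
eigenvalue $E$. For $m_0\ge0$ and $T>0$, set
\[
\omega(m)=\min\big(4(m-m_0)_+,T\big),\qquad
M=\sup_m|a_m|e^{\omega(m)}<\infty .
\]
As $\omega$ is $4$-Lipschitz, the equation $H_kv=Ev$ gives, with an absolute
constant $C_1$,
\begin{equation}\label{weighted}
|m(m+1)-E|\,|a_m|e^{\omega(m)}\le C_1|\eps|(1+k^2)M .
\end{equation}

i. \emph{The zonal eigenfunction.} Take $k=0$, $E=E_{l,0}$ and $m_0=l$. For
$m\ne l$ we have $|m(m+1)-E|\ge1$. Hence $M=|a_l|\le1$, and letting
$T\to\infty$ we get
\[
|a_m|\lesssim|\eps|\,e^{-4(m-l)_+},\qquad m\ne l .
\]
Also $\sum_{m\ne l}a_m^2\le\|V_0v\|^2\lesssim\eps^2$, so we may choose the sign
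so that $a_l=1+O(\eps^2)$. Summing with \eqref{leg} proves \eqref{zonal}.

ii. \emph{The other eigenfunctions in the window.} Take $E=E_{l',k}$, which is
at most $l(l+1)+1$, and
\[
m_0=l+1+\frac{2C_1|\eps|k^2}{l+1} .
\]
By \eqref{crude}, $m_0\le2(l+1)$ for small $\eta$. For $m>m_0$,
\[
m(m+1)-E\ge(2l+2)(m-l)-1\ge4C_1|\eps|k^2\ge2C_1|\eps|(1+k^2).
\]
So \eqref{weighted} gives $M\le\max(1,M/2)$, that is $M\le1$. Letting
$T\to\infty$, we get $|a_m|\le e^{-4(m-m_0)_+}$. For $m>m_0$, the inequalities
$|k|\le m$ and $|k|\le2m_0$ give
\[
\frac{k^2}{3m_0}-\frac{k^2}{3m}\le\frac23(m-m_0).
\]
Since $1\le y\le3$, the terms $|a_m|\exp(my-k^2/3m)$ are bounded by a sequence
which decays geometrically on both sides of $m_0$. Therefore
\[
|v_{l',k}(s)|\lesssim\exp\Big(m_0y-\frac{k^2}{3m_0}\Big)
\le\exp\Big(ly+3+\Big(6C_1|\eps|-\frac16\Big)\frac{k^2}{l+1}\Big),
\]
which proves \eqref{partner}.

In both cases the series converges uniformly on the lines $|\Im s|=3$, hence on
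the strip by the maximum principle. This gives the extensions.
\end{proof}

\subsection{Inverting the almost triangular system}

Let $\mathcal A$ be the Banach space of functions
\[
G(s)=\sum_{n\ge0}G_n\cos2ns,\quad G_n\in\R,\qquad
\|G\|_{\mathcal A}=\sum_{n\ge0}e^{4n}|G_n|<\infty .
\]
Suppose that $G$ is even, $\pi$-periodic, real on $\R$, holomorphic in
$\{|\Im s|<3\}$ and continuous up to the boundary. Suppose also that
$|G|\le De^{2ly}$ on the lines $|\Im s|=y$, for $y=1$ and $y=3$. Shifting
contours gives $|G_n|\le2De^{2(l-n)y}$. We use $y=1$ for $n\le l$ and $y=3$ for
$n>l$, and obtain
\begin{equation}\label{twolines}
\|G\|_{\mathcal A}\lesssim De^{4l} .
\end{equation}
By \eqref{Rl}, \eqref{leg}, Lemma \ref{growth} and \eqref{twolines}, we thus
have
\begin{equation}\label{perturb}
\big\|R_l-(\Leg_l^0)^2\big\|_{\mathcal A}
\le C_2\,e^{4l}\Big(|\eps|+\sum_{(l',k)\in\mathcal N_l}
e^{-k^2/(4(l+1))}\Big),
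\end{equation}
with an absolute constant $C_2$.

\begin{lemma}\label{basislemma}
If $\eta$ is small enough, every $G\in\mathcal A$ can be written
\[
G=\sum_{l\ge0}\gamma_lR_l\quad\text{in }\mathcal A,\qquad
\sum_{l\ge0}e^{4l}|\gamma_l|\le2\|G\|_{\mathcal A} .
\]
\end{lemma}

\begin{proof}
By \eqref{fourier} in the appendix, $(\Leg_l^0)^2$ is a combination of
$1,\cos2s,\dots,\cos2ls$ with nonnegative coefficients. The last one is $d_0=1$
if $l=0$, and $d_l=2(2l+1)\alpha_l^2\ge1$ if $l\ge1$. For $l\ge1$, positivity
and \eqref{Pcosh} give
\[
\big\|(\Leg_l^0)^2\big\|_{\mathcal A}\le2(2l+1)P_l(\cosh2)^2
\le\frac{d_l\,e^{4l}}{(1-e^{-4})^2}\le\frac54\,d_l\,e^{4l} .
\]
Hence $\|(\Leg_l^0)^2-d_l\cos2ls\|_{\mathcal A}\le\frac14d_le^{4l}$ for all
$l\ge0$.

Apply Lemma \ref{count} with $\gamma=1/(8C_2)$, and take $\eta\le1/(8C_2)$. By
\eqref{perturb},
\[
\big\|d_l^{-1}R_l-\cos2ls\big\|_{\mathcal A}\le\tfrac12e^{4l}
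=\tfrac12\|\cos2ls\|_{\mathcal A} .
\]
The space $\mathcal A$ is a weighted $\ell^1$ space. The operator
$\mathcal T$ defined by $\mathcal T(\cos2ls)=d_l^{-1}R_l$ therefore satisfies
$\|\mathcal T-\mathrm{Id}\|\le1/2$, and $\|\mathcal T^{-1}\|\le2$. We take
$\gamma_l=d_l^{-1}(\mathcal T^{-1}G)_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expansion}]
The first assertion says that $\mathcal N_1$ is empty, which is part of Lemma
\ref{count}. As $\mathcal N_0$ and $\mathcal N_1$ are empty, \eqref{perturb}
gives
\[
\|R_0-1\|_{\mathcal A}+\|R_1-3\cos^2s\|_{\mathcal A}\lesssim|\eps| .
\]
By \eqref{firstorder} and \eqref{twolines}, the function
\[
G=F(K-1)+\eps R_0-\tfrac43\eps R_1
\]
thus satisfies $\|G\|_{\mathcal A}\lesssim\eta|\eps|$. We expand it by Lemma
\ref{basislemma} and divide by $F$. Since $R_l/F=4\pi\Pi_l$ and
$\Pi_0=1/\Area(g_w)$ is constant, we obtain the expansion of $K$, with
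$c_1=4\pi(\frac43\eps+\gamma_1)$ and $c_l=4\pi\gamma_l$ for $l\ge2$.
Convergence in $\mathcal A$ implies uniform convergence on $S^2$.
\end{proof}

This completes the proof of Theorem \ref{main}, and of Corollary \ref{cor}.

\section{Further remarks and conjectures}\label{further}

\subsection{Where the hypotheses are used}

The mirror symmetry puts $K$ in the space $\mathcal A$ of even $\pi$-periodic
functions, which is the space spanned by the $R_l$. Analyticity provides the
exponential weights which make the system $(R_l)$ diagonally dominant.

The condition that $w$ be close to a nonzero \emph{constant} plays two roles.
It gives the twist of Lemma \ref{twist}. It also says that, to first order, the
nonconstant part of $K$ is a spherical harmonic of degree two. Thus the only
coefficient $c_l$, $l\ge1$, which is as large as $|\eps|$ is $c_1$. For this
coefficient, and only for it, the loss $|\eps|^{-1}$ of Lemma \ref{quadratic}
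can be removed by a rotation.

\subsection{Other ellipsoids}

For large eccentricities, both the a priori bound of Lemma \ref{gauge} and the
smallness of the constants are lost. For triaxial ellipsoids, the curvature
depends on two variables, and one window for each $l$ is no longer enough. The
Laplacian still commutes with a second operator, and Section \ref{reform} makes
little use of the rotational symmetry. This suggests the following statement,
which we have not proved.

\begin{conjecture}
Every ellipsoid in $\R^3$ whose three axes have ratios close enough to $1$ is
spectrally determined.
\end{conjecture}

\appendix

\section{Technical results on Legendre functions}

Let $\alpha_j=4^{-j}\binom{2j}{j}=\frac1\pi\int_0^\pi\cos^{2j}t\,dt$. We have
$\alpha_j\lesssim(j+1)^{-1/2}$, and $\alpha_j^2\ge1/(4j)$ for $j\ge1$. By
H\"older's inequality, $\alpha_j\alpha_{m-j}\le\alpha_m$. The generating
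function of the Legendre polynomials gives the classical formula
\begin{equation}\label{fourier}
P_m(\cos\xi)=\sum_{j=0}^m\alpha_j\alpha_{m-j}\,e^{i(m-2j)\xi} .
\end{equation}
Consequently, if $|\Im\xi|\le\tau$ with $\tau>0$, then
\begin{equation}\label{Pcosh}
|P_m(\cos\xi)|\le P_m(\cosh\tau)\le\frac{\alpha_me^{m\tau}}{1-e^{-2\tau}} .
\end{equation}

\begin{lemma}\label{legendre}
Estimate \eqref{leg} holds for all $|k|\le m$.
\end{lemma}

\begin{proof}
We may assume that $m\ge1$ and $k\ge0$. The addition theorem
\[
(2m+1)P_m(\cos s\cos s'+\sin s\sin s'\cos\theta)
=\sum_{|j|\le m}\Leg_m^j(s)\Leg_m^j(s')e^{ij\theta}
\]
is an identity between entire functions. Take $s'=\bar s$, and replace $\theta$
by $\theta-2it$, where $t=(k/m)\tanh y\in[0,1]$. With $a=|\sin s|^2$ and
$b=|\cos s|^2$, we get
\begin{equation}\label{addition}
|\Leg_m^k(s)|^2e^{2kt}\le\frac{2m+1}{2\pi}\int_{-\pi}^\pi|P_m(z_\theta)|\,d\theta,
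\qquad z_\theta=b+a\cos(\theta-2it).
\end{equation}
Here $a+b=\cosh2y$ and $1\le\sinh^2y\le a,b\le\cosh^2y$.

Write $z_0=\cosh D$ with $D>0$. Since $z_0=\cosh2y+2a\sinh^2t$, we have
$D\ge2$ and $\cosh(D/2)\le\cosh y\cosh t$. The function $\log\cosh$ is convex,
and $\log\cosh t\le t^2/2$. Hence
\begin{equation}\label{D}
D\le2y+t^2\coth y .
\end{equation}

For $\beta\ge0$, a direct computation gives
\[
|\beta+a\cos(\theta-2it)|^2=(\beta+a\cosh2t)^2
-2\beta a\cosh2t\,(1-\cos\theta)-a^2\sin^2\theta .
\]
We apply this with $\beta=b\pm1$. All the parameters are bounded and
$(b+1)a\ge2$. There is thus a small absolute constant $c>0$ such that, for
$|\theta|\le\pi$,
\[
\tfrac12\big(|z_\theta+1|+|z_\theta-1|\big)\le\cosh(D-c\theta^2),\qquad
D-c\theta^2\ge1 .
\]
If $z_\theta=\cos\xi$, the left-hand side equals $\cosh(\Im\xi)$. By
\eqref{Pcosh},
\[
|P_m(z_\theta)|\lesssim m^{-1/2}e^{mD}e^{-cm\theta^2} .
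\]
The integration in $\theta$ gains a second factor $m^{-1/2}$. So
\eqref{addition} and \eqref{D} yield
\[
|\Leg_m^k(s)|^2\lesssim\exp\big(2my+mt^2\coth y-2kt\big)
=\exp\Big(2my-\frac{k^2}m\tanh y\Big).
\]
This proves the lemma, since $\tanh y\ge\tanh1>2/3$.
\end{proof}

\end{document}
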